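\documentclass[12pt]{article}
\usepackage{fullpage, amssymb, amsmath, amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\DeclareMathOperator{\Suc}{Suc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\ip}[2]{\langle #1, #2\rangle}

\begin{document}

\title{Exact Direct Product Theorems for\\ Quantum Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A direct product theorem (DPT) bounds the probability of solving $k$ independent instances of a problem with a limited budget. For quantum query algorithms, general DPTs have been available for functions since the work of Lee and Roland, but the case of relations (search problems) has remained open. We prove a DPT for every relation and every input distribution. If one instance cannot be solved with probability above $1-\eps$ using fewer than $T$ quantum queries, then $\alpha\eps Tk$ queries solve $k$ instances with probability at most $(1-\eps+5\alpha\ln(1/\alpha)\eps)^k$. This is optimal up to the constant $5$. We also determine the exact rate of decay. For every relation, every distribution and every $r>0$, the $k$-th root of the best success probability with $rk$ queries converges to a value given by semidefinite programs on a single instance.

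The main step is a proof that a discounted form of the multiplicative adversary bound is tight: its dual solution is an average of the outputs of short quantum algorithms. The same step gives an XOR lemma, a generalized threshold DPT that answers a question of Drucker, and DPTs for interaction with stateful quantum systems. It also shows that salting protects every cryptographic game of challenge--response form against preprocessing, with an additive loss of $O(S/K)$ for $S$ qubits of advice and $K$ salts.
\end{abstract}

\section{Introduction}

\subsection{Direct product theorems}

A \emph{relation} $P\subseteq X\times B$ specifies a task: given query access to an input $x\in X$, output some $a\in B$ with $(x,a)\in P$. Computing a total or partial function is the special case in which the answer is unique. In the $k$-fold task $P^{\otimes k}$ we must give a valid answer for each of $k$ inputs. An algorithm with $T$ queries and success probability $p$ can be run $k$ times, which uses $Tk$ queries and succeeds with probability $p^k$. A \emph{direct product theorem} (DPT) says that one cannot do much better. An \emph{XOR lemma} is the analogous statement for computing the parity $f^{\oplus k}$ of $k$ values of a Boolean function $f$.

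For classical query algorithms the question is well understood. Shaltiel~\cite{Sha} observed that the ideal statement is false in the average case, because an algorithm can move queries from instances that turn out to be easy to instances that turn out to be hard. Drucker~\cite{Dru} showed that this is essentially the only obstruction. He proved that if $T$ queries give success at most $1-\eps$ for a relation, then $\alpha\eps Tk$ queries give success at most $(1-\eps+6\alpha\ln(1/\alpha)\eps)^k$ on $k$ independent inputs. He also proved an XOR lemma and a ``generalized threshold'' DPT, and asked whether the latter has a quantum analogue. Ben-David and Blais~\cite{BB} have since strengthened the classical theorems.

The classical proofs rest on the fact that the $k$ inputs remain independent after conditioning on what the algorithm has seen. A quantum algorithm queries the inputs in superposition and measures them jointly, and no such fact is available. Quantum DPTs were first proved for specific problems, such as search, OR and symmetric functions~\cite{Aar,KSdW,ASdW}. They were then proved for lower-bound \emph{methods}: the multiplicative adversary method~\cite{Spa,AMRR} and the polynomial method~\cite{She}. Lee and Roland~\cite{LR} obtained a worst-case DPT and XOR lemma for all functions. They did so by converting the additive adversary bound, which is tight, into a multiplicative one.

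That argument reduces the computation of a function to the generation of a fixed quantum state. A relation offers no such state, since its answer is not unique, and the error of an algorithm for a relation cannot in general be reduced by repetition. Beame, Kornerup and Whitmeyer~\cite{BKW} recently discussed this gap. Building on~\cite{JZ}, they proved strong ``selective'' DPTs for all functions, and for those relations whose hardness is witnessed by a multiplicative adversary. They also proved a list-decoding DPT for Boolean functions. Whether every hard relation has such a witness was not known. Even more recently, Ben-David and Ebtehaj~\cite{BE} gave average-case versions of the quantum composition, direct sum and direct product theorems, using a multiplicative variant of the $\gamma_2$ norm. Priority for the average-case quantum setting is theirs. We know of no earlier quantum DPT that covers every relation, and none that identifies the rate of decay in general.

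\subsection{Our results}

Our first result holds for every relation and every input distribution.

\begin{theorem}\label{main}
Let $P$ be a relation, $\mu$ a distribution on its inputs, and $T\geq 1$ an integer. Suppose that every quantum algorithm making fewer than $T$ queries solves $P$ with probability at most $1-\eps$ under $\mu$. Then for $0<\alpha\leq 1/e$, every quantum algorithm making at most $\alpha\eps Tk$ queries solves $P^{\otimes k}$ under $\mu^{\otimes k}$ with probability at most
\[ \bigl(1-\eps+5\alpha\ln(1/\alpha)\,\eps\bigr)^k . \]
\end{theorem}

The query bound and the form of the probability bound are those of the classical theorem. An example in the style of Shaltiel's shows that for $\eps\leq 1/2$ only the constant $5$ can be improved.

Theorem~\ref{main} uses only one point of the tradeoff between queries and success for $P$. Our second result describes each individual problem exactly. Let $O_x$ be the query unitary for input $x$, and put
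\[ \delta:=\sum_x\sqrt{\mu(x)}\,\ket{x},\qquad U:=\sum_x\proj{x}\otimes O_x,\qquad W_a:=\sum_{x:\,(x,a)\in P}\proj{x}. \]
For $0<z<1$, consider the following semidefinite program over Hermitian $|X|\times|X|$ matrices $\Gamma$:
\begin{equation}\label{sdp}
V_z\ :=\ \inf\Bigl\{\ip{\delta}{\Gamma\delta}\ :\ \Gamma\succeq W_a\ \text{ for all }a\in B,\quad z^2\,U^*(\Gamma\otimes I)U\preceq\Gamma\otimes I\Bigr\}.
\end{equation}

\begin{theorem}\label{exact}
Suppose some input in the support of $\mu$ has a valid answer. Let $s_k(Q)$ be the best success probability of a quantum algorithm with at most $Q$ queries for $P^{\otimes k}$ under $\mu^{\otimes k}$. Then for every $r>0$,
\[ \lim_{k\to\infty}s_k(rk)^{1/k}\ =\ \inf_{0<z<1}z^{-2r}V_z . \]
Moreover, $s_k(rk)^{1/k}$ is at most this limit for every $k$.
\end{theorem}

No constant factor is lost here, either in the number of queries or in the exponent.

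Let $Q_\eps(P)$ be the least number of quantum queries needed to solve $P$ with error at most $\eps$ on every input. Theorem~\ref{main} extends the worst-case DPT of~\cite{LR} from functions to relations.

\begin{theorem}\label{worst}
Let $0<\eps<1$ and suppose $1\leq Q_\eps(P)<\infty$. Every quantum algorithm making at most $\eps\, Q_\eps(P)\,k/50$ queries has worst-case success probability at most $(1-3\eps/5)^k$ for $P^{\otimes k}$.
\end{theorem}

A family $\cA$ of subsets of $[k]$ is \emph{monotone} if it is closed under taking supersets. The next theorem controls the probability that the set of solved instances lies in any such family. It answers Question~3 of~\cite{Dru}, in the average case and for all relations.

\begin{theorem}\label{threshold}
Suppose that every quantum algorithm making fewer than $T$ queries solves $P$ with probability at most $p$ under $\mu$, where $T\geq1$ is an integer. Let $0<\gamma\leq 1/2$. Run a quantum algorithm making at most
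\[ \frac{\gamma^2}{48\ln^2(12/\gamma)}\,Tk \]
queries on $k$ independent inputs from $\mu$, and let $J\subseteq[k]$ be the set of instances it solves. Then for every monotone family $\cA$,
\[ \Pr[J\in\cA]\ \leq\ e^{\gamma k}\,\Pr[D\in\cA], \]
where $D$ contains each $j\in[k]$ independently with probability $\min(1,p+\gamma)$.
\end{theorem}

We also obtain an XOR lemma whose base tends to the ideal value $1-2\eps$.

\begin{theorem}\label{xor}
Under the hypothesis of Theorem~\ref{main}, with $P$ a Boolean function $f$ and $0<\alpha\leq1/e$, every quantum algorithm making at most $\alpha\eps Tk$ queries computes $f^{\oplus k}$ under $\mu^{\otimes k}$ with probability at most
\[ \tfrac12\Bigl(1+\bigl(1-2\eps+11\alpha\ln(1/\alpha)\,\eps\bigr)^k\Bigr). \]
\end{theorem}

Our last result concerns \emph{salting}, the standard defense against preprocessing attacks. In a \emph{challenge game}, an oracle $x\sim\mu$ and a challenge $c\sim\nu_x$ are drawn. The attacker receives $c$, queries $x$ (in either direction), outputs $a$, and wins with probability $w(x,c,a)$. Examples are inverting a random function, finding collisions, and distinguishing a generator's output from random. Let $\omega(t)$ be the best winning probability with at most $t$ quantum queries.

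In the \emph{salted} game there are $K$ independent oracles. The attacker first studies all of them without restriction and keeps $S$ qubits. It then receives a uniform $j\in[K]$ and a challenge for the $j$-th oracle, and may make $T$ queries to the oracles before answering.

\begin{theorem}\label{salt}
For every challenge game, all integers $S,T,K\geq1$ and all $0<\eta\leq1$, the attacker wins the salted game with probability at most
\[ e^{3\eta}\left(\omega\Bigl(\frac{2T\ln(2K)}{\eta}\Bigr)+\frac{S/\eta+2}{K}\right). \]
\end{theorem}

With $\eta=1$ the bound is $O(\omega(2T\ln 2K)+S/K)$. A term of this kind is unavoidable, since the attacker can store answers for some of the salts. The generic quantum bounds that we know have $ST/K$ in its place~\cite{CGLQ,Liu}. Dong, Liu and Wu~\cite{DLW} removed the factor $T$ for classical attackers, and for quantum attackers in the special case of property-finding games. Theorem~\ref{salt} covers all challenge games and allows quantum advice.

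\subsection{Our methods}

Drucker~\cite{Dru} describes an algorithm as a gambler who holds a \emph{fortune} at each of $k$ tables. We borrow the word. For us a fortune is a matrix $\Gamma$ satisfying the second constraint of~\eqref{sdp}, so that one query raises its expectation by a factor of at most $z^{-2}$. A tensor product of fortunes is again a fortune, and it follows at once that $Q$ queries solve $k$ instances with probability at most $z^{-2Q}V_z^k$. This half of the argument is the multiplicative adversary method of \v{S}palek~\cite{Spa}, with a particularly simple output condition.

The difficulty is to show that a hard problem \emph{has} a cheap fortune. We do not start from an additive adversary. We show instead that a large value of $V_z$ yields a good algorithm.

The dual of~\eqref{sdp} describes a device with a feedback loop. The device receives the initial state, emits part of its state as output, and sends the rest through the oracle and back to itself. Each trip around the loop multiplies the amplitude by $z$. Without the damping this is a \emph{transducer}, in the sense of Belovs, Jeffery and Yolcu~\cite{BY,BJY}, who showed how to run such a device approximately by feeding in its input in equal portions. We use their procedure, and observe that with damping it leads to an exact identity. If $g_t$ is the output emitted after $t$ trips, then the damped device outputs $\sum_tz^tg_t$, while the procedure with $t$ queries outputs the $t$-th Fej\'er mean of the series $\sum_s g_s$. The first of these is a convex combination of the second. Hence
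\[ \sqrt{V_z}\ \leq\ \bE\sqrt{\text{best success probability with $\bt$ queries}}, \]
where $\bt$ is a random budget with $\Pr[\bt=t]$ proportional to $(t+1)z^t$.

This inequality has no additive error, so it remains useful when success probabilities are exponentially small. Applied to one instance it gives Theorem~\ref{main}. Applied to $k$ instances it gives Theorem~\ref{exact}. The idea of discounting success by the number of queries also appears in the classical work of Ben-David and Blais~\cite{BB}.

The threshold theorem needs another ingredient, because joint quantum strategies can hedge across independent games~\cite{MW}. We prove a version of Impagliazzo's hardcore lemma~\cite{Imp} for relations, and use it to build two fortunes, one for success and one for failure. (Hardcore lemmas were used for generalized threshold theorems in the circuit model in~\cite{HS}.) For salting, we follow~\cite{CGLQ,Liu} in running the attacker repeatedly. We then bound a trace moment by weighting each salt with a fortune before its first use and with the inverse of a fortune after its last use.

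\subsection{Organization of the paper}

Section~\ref{prelim} fixes the model. We prove Theorem~\ref{main} in Section~\ref{mainsec}. In Section~\ref{tightsec} we prove Theorem~\ref{exact} and show that Theorem~\ref{main} is tight. Theorems~\ref{worst}, \ref{threshold}, \ref{xor} and~\ref{salt} are proved in Sections~\ref{worstsec}, \ref{threshsec}, \ref{xorsec} and~\ref{saltsec}, respectively. Section~\ref{dynsec} treats stateful systems, and Section~\ref{opensec} lists some open questions.

\section{Preliminaries}\label{prelim}

All Hilbert spaces are complex and finite-dimensional, and $\preceq$ is the positive semidefinite order. We often omit tensor factors of the identity. We use four standard facts; see~\cite{Wat} for these and for background.

\begin{itemize}
\item If $0\preceq A\preceq A'$ and $0\preceq C\preceq C'$, then $A\otimes C\preceq A'\otimes C'$.
\item If $\phi\in E\otimes H$ and $\phi'\in E\otimes H'$ have the same reduced operator on $E$, and $\dim H\leq\dim H'$, then $\phi'=(I\otimes F)\phi$ for some isometry $F:H\to H'$.
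\item (Slater.) If a semidefinite minimization program is strictly feasible and bounded below, then its dual has the same value and attains it.
\item (Minimax.) If $Y$ is compact and convex, $Z$ is convex, both are finite-dimensional, and $\Phi(y,z)$ is affine in each argument, then $\min_y\sup_z\Phi=\sup_z\min_y\Phi$.
\end{itemize}

\subsection{Games and quantum query algorithms}

It costs nothing to work with objects more general than relations. A \emph{game} $G$ consists of a space $E$, a unit vector $\delta\in E$, a unitary $U$ on $E\otimes M$ for some space $M$, a finite answer set $B$, and Hermitian operators $(W_a)_{a\in B}$ on $E$ of norm at most $1$. The game is \emph{positive} if every $W_a\succeq0$.

An algorithm has its own space $H=(M\otimes R)\oplus R'$, where $R$ and $R'$ are arbitrary. A \emph{query} applies $U$ to $E\otimes M\otimes R$ and the identity to $E\otimes R'$. The joint state starts as $\delta\otimes h$, for a unit vector $h\in H$. The algorithm alternates queries with unitaries on $H$, reaches a state $\psi$, and performs a projective measurement $(\Pi_a)_{a\in B}$ on $H$. Its \emph{score} is
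\[ \ip{\psi}{\textstyle\sum_aW_a\otimes\Pi_a\,\psi}. \]
For real $t\geq0$, let $\Suc_t(G)$ be the supremum of the score over algorithms with at most $t$ queries. Randomness and intermediate measurements can be simulated in the usual way. The summand $R'$ allows an algorithm to skip a query, and several algorithms can be run in superposition on the direct sum of their spaces.

A relation $P$ and a distribution $\mu$ define a positive game, with $E=\bC^X$ and with $\delta$, $U$, $W_a$ as in the Introduction. The score in this game is the success probability under $\mu$. The unitaries $O_x$ may be arbitrary, provided that controlled queries are allowed. For the standard oracle $\ket{i,b}\mapsto\ket{i,b\oplus x_i}$, control is free, because the oracle fixes the states in which $b$ is in uniform superposition.

The \emph{product} $G_1\otimes\dots\otimes G_k$ has space $E=\bigotimes_jE_j$, initial vector $\bigotimes_j\delta_j$ and query space $\bigoplus_jM_j$. On $E\otimes M_j$ its unitary acts as $U_j$. The payoff of an answer $(a_1,\dots,a_k)$ is $\bigotimes_jW_{a_j}$. For relations this is the usual model for $P^{\otimes k}$, in which the instance being queried may be in superposition.

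We call a vector $u\in E\otimes K$ \emph{reachable with $t$ queries} if some $t$-query algorithm has $K$ as a subspace of $H$, and $u$ is the projection of its final state onto $E\otimes K$. In particular $\|u\|\leq1$.

\begin{lemma}\label{lcu}
If $u_1,\dots,u_n\in E\otimes K$ are reachable with $t$ queries, and $c_1,\dots,c_n\geq0$ have sum at most $1$, then $\sum_ic_iu_i$ is reachable with $t$ queries.
\end{lemma}

\begin{proof}
The zero vector is reachable, so we may assume that the sum is $1$. Run the $n$ algorithms in superposition, with amplitudes $\sqrt{c_i}$. The resulting space contains $K\otimes\bC^n$, and the component of the final state there is $\sum_i\sqrt{c_i}\,u_i\otimes\ket{i}$. Take the copy of $K$ given by the unit vector $\sum_i\sqrt{c_i}\,\ket{i}$.
\end{proof}

\subsection{A random query budget}

For $0<z<1$, let $\bt$ be the random nonnegative integer with
\[ \Pr[\bt=t]\ =\ c_t\ :=\ (1-z)^2(t+1)z^t . \]
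Summing the series gives $\Pr[\bt\geq N]=z^N(1+N(1-z))$ for integers $N\geq0$. Thus, if $N\geq1$ and $z=e^{-s/N}$ with $s>0$, then
\begin{equation}\label{tail}
\Pr[\bt\geq N]\ \leq\ (1+s)e^{-s}\ \leq\ 2e^{-s/2}.
\end{equation}
The following choice of parameters is used twice.

\begin{lemma}\label{params}
Let $0<\alpha\leq1/e$ and $0\leq\eps\leq1$, and let $T\geq1$ be an integer. Put $\beta:=\alpha\ln(1/\alpha)$ and $z:=\alpha^{1/T}$. Then $\Pr[\bt\geq T]\leq2\beta$ and $z^{-2\alpha\eps T}\leq1+3\beta\eps$.
\end{lemma}

\begin{proof}
Apply~\eqref{tail} with $N=T$ and $s=\ln(1/\alpha)\geq1$. This gives the bound $(1+s)\alpha\leq2\beta$. Next, $z^{-2\alpha\eps T}=e^{2\beta\eps}$, and $2\beta\eps\leq2/e$. By convexity $e^y\leq1+1.5y$ on $[0,2/e]$, since this holds at both endpoints.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{mainsec}

\subsection{Fortunes}

Fix $0<z<1$. A Hermitian operator $\Gamma$ on $E$ is a \emph{fortune} for the game $G$ if
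\[ z^2\,U^*(\Gamma\otimes I_M)U\ \preceq\ \Gamma\otimes I_M . \]
Its \emph{value} is $\ip{\delta}{\Gamma\delta}$. Comparing least eigenvalues on the two sides shows that every fortune is positive semidefinite. Sums of fortunes are fortunes, and so is any positive semidefinite operator that commutes with $U$.

As in~\eqref{sdp}, let $V_z(G)$ be the infimum of the values of the fortunes satisfying $\Gamma\succeq W_a$ for all $a$. Taking $\Gamma=I$ shows that $0\leq V_z(G)\leq1$. All of our bounds are continuous in the values of the fortunes used. We will therefore speak of an \emph{optimal} fortune, even though the infimum may only be approached.

\begin{lemma}\label{progress}
1. If $\Gamma_j$ is a fortune for $G_j$ for each $j\in[k]$, then $\bigotimes_j\Gamma_j$ is a fortune for $G_1\otimes\dots\otimes G_k$.

\smallskip
2. If $\Gamma$ is a fortune, then a query increases $\ip{\phi}{\Gamma\phi}$ by a factor of at most $z^{-2}$, for any vector $\phi\in E\otimes H$. Hence the final state $\psi$ of a $Q$-query algorithm satisfies $\ip{\psi}{\Gamma\psi}\leq z^{-2Q}\ip{\delta}{\Gamma\delta}$.

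\smallskip
3. For positive games, $\Suc_Q(G_1\otimes\dots\otimes G_k)\leq z^{-2Q}\prod_jV_z(G_j)$.
\end{lemma}

\begin{proof}
1: Both sides of the required inequality are block diagonal with respect to $\bigoplus_jM_j$. The $j$-th block of the inequality is the inequality for $\Gamma_j$, tensored with $\bigotimes_{i\neq j}\Gamma_i\succeq0$.

2: On $E\otimes M\otimes R$ this is the definition, and on $E\otimes R'$ it follows from $\Gamma\succeq0$. Unitaries on $H$ do not change $\ip{\phi}{\Gamma\phi}$.

3: Take optimal fortunes $\Gamma_j$ and let $\Gamma:=\bigotimes_j\Gamma_j$. Then $\bigotimes_jW_{a_j}\preceq\Gamma$ for every answer, so the score is at most $\ip{\psi}{\Gamma\psi}$. Now apply parts 1 and 2.
\end{proof}

\subsection{From the semidefinite program to algorithms}

For an operator $\rho$ on $E\otimes M$, write
\[ \partial\rho\ :=\ \tr_M\rho-z^2\tr_M(U\rho U^*). \]
The program defining $V_z(G)$ is bounded below by $0$, and $\Gamma=2I$ is strictly feasible. Introducing multipliers $\sigma_a$ and $\rho$ for its constraints and applying Slater's theorem, we get
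\begin{equation}\label{dual}
V_z(G)\ =\ \max\Bigl\{\sum_a\tr(W_a\sigma_a)\ :\ \sigma_a\succeq0,\ \ \rho\succeq0,\ \ \sum_a\sigma_a+\partial\rho=\delta\delta^*\Bigr\}.
\end{equation}
The next lemma is the heart of the paper. It does not require the game to be positive.

\begin{lemma}\label{key}
For every game $G$ and every $0<z<1$, there are a space $K=\bigoplus_{a\in B}K_a$ and vectors $u_0,u_1,\ldots\in E\otimes K$ with the following properties. Let $\Pi_a$ be the projection onto $K_a$, and let $\widehat W:=\sum_aW_a\otimes\Pi_a$.

\smallskip
1. Each $u_t$ is reachable with $t$ queries.

\smallskip
2. The vector $\tau:=\sum_{t\geq0}c_tu_t$ satisfies $\ip{\tau}{\widehat W\tau}=V_z(G)$.
\end{lemma}

\begin{proof}
Take an optimal solution of~\eqref{dual}. Let $\tau_a\in E\otimes K_a$ purify $\sigma_a$, where $\dim K_a\geq1$, and put $\tau:=\bigoplus_a\tau_a$. Then $\ip{\tau}{\widehat W\tau}=V_z(G)$. It remains to write $\tau$ in the stated form.

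Let $v\in E\otimes L$ purify $\rho$, where $L=M\otimes R$. The constraint in~\eqref{dual} says exactly that the vectors
\[ \delta\oplus zUv\ \in\ E\otimes(\bC\oplus L)\qquad\text{and}\qquad\tau\oplus v\ \in\ E\otimes(K\oplus L) \]
have the same reduced operator on $E$. So there is an isometry $F:\bC\oplus L\to K\oplus L$, which does not act on $E$, such that
\begin{equation}\label{loop}
F(\delta\oplus zUv)\ =\ \tau\oplus v .
\end{equation}

Define $g_s\in E\otimes K$ and $v_s\in E\otimes L$ by
\[ F(\delta\oplus0)=g_0\oplus v_0,\qquad F(0\oplus Uv_{s-1})=g_s\oplus v_s\quad(s\geq1). \]
All of these vectors have norm at most $1$, so the series $\tau':=\sum_sz^sg_s$ and $v':=\sum_sz^sv_s$ converge. By linearity, $F(\delta\oplus zUv')=\tau'\oplus v'$. Subtracting this from~\eqref{loop} and taking norms gives
\[ z^2\|v-v'\|^2\ =\ \|\tau-\tau'\|^2+\|v-v'\|^2 . \]
Since $z<1$, both differences vanish. Thus
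\begin{equation}\label{abel}
\tau\ =\ \sum_{s\geq0}z^sg_s .
\end{equation}

Now fix $t\geq0$ and consider the following algorithm. Its space is
\[ L\oplus\bigoplus_{s=0}^t\bigl(\bC^{(s)}\oplus K^{(s)}\bigr), \]
where the $\bC^{(s)}$ and $K^{(s)}$ are copies of $\bC$ and $K$. It starts with amplitude $(t+1)^{-1/2}$ in each $\bC^{(s)}$. In step $s=0,1,\dots,t$ it first makes a query on the summand $L$ (unless $s=0$), and then applies $F$ as a map from $\bC^{(s)}\oplus L$ to $K^{(s)}\oplus L$. The summand $K^{(s)}$ is empty before step $s$, so this map can be extended to a unitary on $\bC^{(s)}\oplus K^{(s)}\oplus L$. The algorithm makes $t$ queries.

By induction on $s$, after step $s$ the components of the state in $L$ and in $K^{(s)}$ are
\[ \frac{v_0+\dots+v_s}{\sqrt{t+1}}\qquad\text{and}\qquad\frac{g_0+\dots+g_s}{\sqrt{t+1}} . \]
Later steps do not touch $K^{(s)}$. Identify $\bigoplus_sK^{(s)}$ with $K\otimes\bC^{t+1}$, and take the copy of $K$ given by the uniform unit vector of $\bC^{t+1}$. The component of the final state in this copy is
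\[ u_t\ :=\ \frac1{t+1}\sum_{s=0}^t(g_0+\dots+g_s)\ =\ \sum_{s=0}^t\frac{t+1-s}{t+1}\,g_s . \]
This proves part 1. Finally,
\[ \sum_{t\geq0}c_tu_t\ =\ \sum_{s\geq0}g_s\,(1-z)^2\sum_{t\geq s}(t+1-s)z^t\ =\ \sum_{s\geq0}z^sg_s, \]
which equals $\tau$ by~\eqref{abel}. The double series converges absolutely, so the rearrangement is valid.
\end{proof}

\begin{lemma}\label{value}
For every positive game $G$,
\[ V_z(G)\ \leq\ \Bigl(\bE\sqrt{\Suc_{\bt}(G)}\Bigr)^2\ \leq\ \bE\,\Suc_{\bt}(G). \]
\end{lemma}

\begin{proof}
Run the algorithm that reaches $u_t$. Output $a$ on $K_a$, and output anything on the orthogonal complement of $K$. Payoffs are nonnegative, so the score is at least $\|\widehat W^{1/2}u_t\|^2$. Hence
\[ \sqrt{V_z(G)}\ =\ \|\widehat W^{1/2}\tau\|\ \leq\ \sum_tc_t\|\widehat W^{1/2}u_t\|\ \leq\ \sum_tc_t\sqrt{\Suc_t(G)} . \]
The second inequality in the lemma is Jensen's.
\end{proof}

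\subsection{The direct product theorem}

Part 3 of Lemma~\ref{progress} and Lemma~\ref{value} together give our general DPT.

\begin{theorem}\label{general}
For all positive games $G_1,\dots,G_k$, all $Q\geq0$ and all $0<z<1$,
\[ \Suc_Q(G_1\otimes\dots\otimes G_k)\ \leq\ z^{-2Q}\prod_{j=1}^k\Bigl(\bE\sqrt{\Suc_{\bt}(G_j)}\Bigr)^2 . \]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G$ be the game defined by $P$ and $\mu$, and take $z$ and $\beta$ as in Lemma~\ref{params}. By Lemma~\ref{value},
\[ V_z(G)\ \leq\ 1-\eps+\eps\Pr[\bt\geq T]\ \leq\ 1-\eps+2\beta\eps . \]
By Lemma~\ref{progress}, the success probability on $k$ instances is at most $(z^{-2\alpha\eps T}V_z(G))^k$. Since $V_z(G)\leq1$,
\[ z^{-2\alpha\eps T}V_z(G)\ \leq\ (1+3\beta\eps)V_z(G)\ \leq\ 1-\eps+5\beta\eps . \qedhere \]
\end{proof}

\section{Tightness of the bounds}\label{tightsec}

\subsection{The exact exponent}

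\begin{lemma}\label{mult}
For positive games, $V_z(G\otimes G')=V_z(G)V_z(G')$.
\end{lemma}

\begin{proof}
Tensoring optimal fortunes proves ``$\leq$''. For the converse, take optimal solutions $(\sigma_a,\rho)$ and $(\sigma'_b,\rho')$ of~\eqref{dual} for the two games. Put $\sigma:=\sum_a\sigma_a$ and $\sigma':=\sum_b\sigma'_b$. On $E\otimes E'\otimes(M\oplus M')$ define
\[ \rho''\ :=\ (\rho\otimes\delta'\delta'^*)\oplus(\sigma\otimes\rho'). \]
Then
\[ \partial\rho''\ =\ (\delta\delta^*-\sigma)\otimes\delta'\delta'^*+\sigma\otimes(\delta'\delta'^*-\sigma')\ =\ \delta\delta^*\otimes\delta'\delta'^*-\sigma\otimes\sigma' . \]
So $(\sigma_a\otimes\sigma'_b,\rho'')$ is feasible in~\eqref{dual} for $G\otimes G'$. Its objective value is $V_z(G)V_z(G')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
We prove the statement for any positive game $G$ with $\Suc_0(G)>0$, where $s_k(Q):=\Suc_Q(G^{\otimes k})$.

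Running two algorithms independently shows that $s_{k+l}(Q+Q')\geq s_k(Q)s_l(Q')$. By Fekete's lemma, for each $r\geq0$ the limit
\[ \varphi(r)\ :=\ \lim_k\tfrac1k\ln s_k(rk)\ =\ \sup_k\tfrac1k\ln s_k(rk) \]
exists. This proves the last sentence of the theorem. The function $\varphi$ is nondecreasing and takes values in $[\ln\Suc_0(G),0]$. It is midpoint concave, because $s_{2k}((r+r')k)\geq s_k(rk)s_k(r'k)$. Being bounded, it is therefore concave on $(0,\infty)$.

Fix $r>0$. Lemma~\ref{progress} gives $e^{\varphi(r)}\leq z^{-2r}V_z(G)$ for every $z$. For the reverse inequality, choose $\lambda\geq0$ such that $\varphi(r')\leq\varphi(r)+\lambda(r'-r)$ for all $r'>0$. By monotonicity this holds for $r'=0$ as well. Thus, for all $k$ and $t$,
\[ s_k(t)\ \leq\ e^{k\varphi(t/k)}\ \leq\ e^{k(\varphi(r)-\lambda r)}\,e^{\lambda t}. \]
Take any $\lambda'>\lambda$ and put $z:=e^{-\lambda'/2}$. Apply Lemma~\ref{value} to the game $G^{\otimes k}$, and use Lemma~\ref{mult}:
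\[ V_z(G)^{k/2}\ \leq\ \sum_tc_t\sqrt{s_k(t)}\ \leq\ e^{k(\varphi(r)-\lambda r)/2}\sum_tc_te^{\lambda t/2}. \]
The last sum is finite and does not depend on $k$. Taking $k$-th roots and letting $k\to\infty$, we get $V_z(G)\leq e^{\varphi(r)-\lambda r}$. So $z^{-2r}V_z(G)\leq e^{\varphi(r)+(\lambda'-\lambda)r}$, and we finish by letting $\lambda'$ decrease to $\lambda$.
\end{proof}

As an illustration, let the task be to output a single uniformly random input bit. The operator
\[ \Gamma\ =\ \frac{1+z^2}{2}\bigl(\proj{+}+z^{-2}\proj{-}\bigr) \]
is feasible in~\eqref{sdp}, with value $(1+z^2)/2$. For $r<1/2$, the choice $z^2=r/(1-r)$ gives the bound $2^{H(r)-1}$, where $H$ is the binary entropy function. This is the known optimal rate for recovering $k$ random bits with $rk$ queries~\cite{vD,FGGS}.

\subsection{Tightness of Theorem~\ref{main}}

We adapt Shaltiel's example~\cite{Sha}. Let $\eps\leq1/2$ and $n=4T$. An input consists of a flag, which equals $1$ with probability $\eps$, and an independent uniform string $y\in\{0,1\}^n$. The correct answer is $y$ if the flag is $1$, and a fixed symbol otherwise.

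A quantum algorithm with $t$ queries recovers a uniform $n$-bit string with probability at most $2^{-n}\sum_{i\leq t}\binom ni$~\cite{FGGS}. So fewer than $T$ queries give success at most $1-\eps+\eps e^{-n/8}$.

Now put $q:=\alpha\eps/4$. With $k+\alpha\eps Tk$ queries, a classical algorithm can read all $k$ flags and up to $qk$ of the strings. It succeeds whenever at most $qk$ flags equal $1$. As $k\to\infty$, the $k$-th root of this binomial probability tends to
\[ \Bigl(\frac\eps q\Bigr)^q\Bigl(\frac{1-\eps}{1-q}\Bigr)^{1-q}\ \geq\ (1-\eps)(4/\alpha)^{q}\ \geq\ 1-\eps+\tfrac18\,\alpha\ln(1/\alpha)\,\eps . \]
For large $T$, the extra $k$ queries and the term $e^{-n/8}$ are negligible. So the bound in Theorem~\ref{main} is optimal up to the constant in front of $\alpha\ln(1/\alpha)\eps$.

\section{Proof of Theorem~\ref{worst}}\label{worstsec}

Let $T:=Q_\eps(P)$. Each algorithm with fewer than $T$ queries has a vector of success probabilities, indexed by $X$. These vectors form a convex set, and each of them has an entry below $1-\eps$. By the minimax theorem, there is a distribution $\mu$ under which every such algorithm succeeds with probability at most $1-\eps$.

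Apply Theorem~\ref{main} with $\alpha:=1/50$, for which $5\alpha\ln(1/\alpha)<2/5$. The worst-case success probability for $P^{\otimes k}$ is at most the success probability under $\mu^{\otimes k}$, and so it is at most $(1-3\eps/5)^k$. \qed

\section{Threshold direct product theorems}\label{threshsec}

In this section $G$ is the game defined by a relation $P$ and a distribution $\mu$. We assume the hypothesis of Theorem~\ref{threshold}.

\subsection{A hardcore lemma for relations}

Consider algorithms that may abstain, by outputting a new symbol $\bot$. For such an algorithm $\cB$, let $r_\cB(x)$ be the probability that it does not abstain on input $x$, and let $s_\cB(x)\leq r_\cB(x)$ be the probability that it gives a valid answer. The next lemma assigns each input a price $h(x)$. The average price is at most about $p$, and no short algorithm can profit much by paying $h(x)$ for each attempt to answer.

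\begin{lemma}\label{hardcore}
Let $b\geq1$ be real, let $m\geq1$ be an integer, and put $N:=\lceil T/m\rceil$. There is a function $h:X\to[0,1]$ such that
\[ \Delta\ :=\ \sup_{\cB}\ \bE_\mu[s_\cB-h\,r_\cB]\qquad\text{satisfies}\qquad 0\leq\Delta\leq1/b,\qquad\bE_\mu h+\Delta\leq p+e^{-m/b}. \]
Here $\cB$ ranges over the algorithms that make fewer than $N$ queries.
\end{lemma}

\begin{proof}
Let $\Phi(h,\cB):=\bE_\mu[h+b(s_\cB-h\,r_\cB)]$. Fix $\cB$ and an input $x$, and write $s=s_\cB(x)$ and $r=r_\cB(x)$. We interpret $s/r$ as $0$ when $r=0$.

If $br\leq1$, the choice $h(x)=0$ contributes $bs$ to $\Phi$. If $br>1$, the choice $h(x)=1$ contributes $1-b(r-s)\leq s/r$. Therefore
\[ \min_h\Phi(h,\cB)\ \leq\ \bE_\mu\Bigl[\frac sr\min(1,br)\Bigr]\ \leq\ 1 . \]

Next we claim that $\min(1,br)\leq1-(1-r)^m+e^{-m/b}$. Put $y:=br$, so that $(1-r)^m\leq e^{-ym/b}$. The claim is then clear for $y\geq1$. For $y\in[0,1]$ it holds because the convex function $y-1+e^{-ym/b}$ is at most $e^{-m/b}$ at both endpoints.

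Now consider running $\cB$ $m$ times and outputting the first answer other than $\bot$. This algorithm makes at most $m(N-1)<T$ queries, and it succeeds on $x$ with probability at least $(s/r)(1-(1-r)^m)$. Its success probability under $\mu$ is at most $p$. By the claim, $\min_h\Phi(h,\cB)\leq p+e^{-m/b}$.

The pairs $(s_\cB,r_\cB)$ form a convex set, so the minimax theorem gives a single $h$ with
\[ \bE_\mu h+b\Delta\ \leq\ \min(1,\ p+e^{-m/b}). \]
The algorithm that always abstains shows that $\Delta\geq0$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{threshold}}

Set
\[ b:=3/\gamma,\qquad m:=\lceil b\ln(2/\gamma)\rceil\leq(4/\gamma)\ln(2/\gamma),\qquad s:=2\ln(12/\gamma). \]
Take $N$, $h$ and $\Delta$ from Lemma~\ref{hardcore}, and put $z:=e^{-s/N}$. Then $e^{-m/b}\leq\gamma/2$. By~\eqref{tail}, $\zeta:=\Pr[\bt\geq N]\leq\gamma/6$.

\paragraph{Two fortunes.}
Let $\Theta:=\sum_xh(x)\proj{x}$. Let $G'$ be the game with the same $\delta$ and $U$ as $G$, with payoff $W_a-\Theta$ for each $a\in B$, and with payoff $0$ for $\bot$. Then $\Suc_{N-1}(G')=\Delta$.

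Apply Lemma~\ref{key} to $G'$, and put $u:=\sum_{t<N}c_tu_t$. By Lemma~\ref{lcu}, $u$ is reachable with $N-1$ queries. An algorithm that reaches $u$ and abstains outside $K$ has score $\ip{u}{\widehat Wu}$, so this number is at most $\Delta$. We also have $\|\tau-u\|\leq\zeta$, and $\|\tau\|$, $\|u\|$ and $\|\widehat W\|$ are all at most $1$. Hence
\[ V_z(G')\ =\ \ip{\tau}{\widehat W\tau}\ \leq\ \Delta+2\zeta . \]

Let $\Gamma'$ be an optimal fortune for $G'$, and define
\[ \Gamma_1:=\Theta+\Gamma',\qquad\Gamma_0:=I-\Theta . \]
Both are fortunes, since $\Theta$ and $I-\Theta$ are positive semidefinite and commute with $U$. They satisfy
\begin{equation}\label{dom}
\Gamma_1\succeq W_a\ \text{ for all }a\in B,\qquad\Gamma_0+\Gamma_1\succeq I .
\end{equation}
Their values $q_1$ and $q_0$ satisfy
\begin{equation}\label{qs}
q_1\ \leq\ \bE_\mu h+\Delta+2\zeta\ \leq\ p+\gamma,\qquad1\ \leq\ q_0+q_1\ \leq\ 1+\Delta+2\zeta\ \leq\ 1+2\gamma/3 .
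\end{equation}

\paragraph{Comparison of operators.}
Fix an answer $(a_1,\dots,a_k)$. The projection onto the inputs for which the solved set lies in $\cA$ is
\[ \sum_{J\in\cA}\ \bigotimes_{j=1}^kY_{j,[j\in J]},\qquad\text{where }Y_{j,1}:=W_{a_j}\text{ and }Y_{j,0}:=I-W_{a_j}. \]
We replace $(Y_{j,0},Y_{j,1})$ by $(\Gamma_0,\Gamma_1)$, one coordinate at a time. At any stage, the sum has the form $Y_{j,0}\otimes C_0+Y_{j,1}\otimes C_1$, where $C_0$ and $C_1$ act on the other coordinates. All factors are positive semidefinite and $\cA$ is monotone, so $0\preceq C_0\preceq C_1$. By~\eqref{dom},
\begin{align*}
Y_{j,0}\otimes C_0+Y_{j,1}\otimes C_1\ &=\ I\otimes C_0+W_{a_j}\otimes(C_1-C_0)\\
&\preceq\ (\Gamma_0+\Gamma_1)\otimes C_0+\Gamma_1\otimes(C_1-C_0)\\
&=\ \Gamma_0\otimes C_0+\Gamma_1\otimes C_1 .
\end{align*}
So for every answer, the projection is dominated by the same operator
\[ \Lambda\ :=\ \sum_{J\in\cA}\bigotimes_{j=1}^k\Gamma_{[j\in J]} . \]

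\paragraph{Conclusion.}
By part 1 of Lemma~\ref{progress}, $\Lambda$ is a fortune for $G^{\otimes k}$. By part 2, a $Q$-query algorithm satisfies
\[ \Pr[J\in\cA]\ \leq\ z^{-2Q}\sum_{J\in\cA}q_1^{|J|}q_0^{k-|J|}\ =\ z^{-2Q}(q_0+q_1)^k\Pr[D'\in\cA], \]
where $D'$ contains each index independently with probability $q_1/(q_0+q_1)$. By~\eqref{qs} this probability is at most $\min(1,p+\gamma)$, so $\Pr[D'\in\cA]\leq\Pr[D\in\cA]$ by monotonicity. Also $(q_0+q_1)^k\leq e^{2\gamma k/3}$.

Finally, $6sm\leq48\ln^2(12/\gamma)/\gamma$, so the query bound in the theorem gives $Q\leq\gamma Tk/(6sm)$. Therefore $z^{-2Q}\leq e^{2sQm/T}\leq e^{\gamma k/3}$. Multiplying the three estimates completes the proof. \qed

\section{Proof of the XOR lemma}\label{xorsec}

\begin{proof}[Proof of Theorem~\ref{xor}]
Let $Z:=\sum_x(-1)^{f(x)}\proj{x}$. Let $G$ be the game with answers $a\in\{+1,-1\}$ and payoffs $W_a:=aZ$. The score of an algorithm in $G$ is its bias, that is, twice its success probability minus $1$. Thus $\Suc_{T-1}(G)\leq1-2\eps$. Take $z$ and $\beta$ as in Lemma~\ref{params}.

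We first bound $V_z(G)$. By Lemma~\ref{key},
\[ V_z(G)\ =\ \sum_{t,t'}c_tc_{t'}\,\mathrm{Re}\,\ip{u_t}{\widehat Wu_{t'}} . \]
Each inner product has absolute value at most $1$. Suppose that $t,t'<T$. Run the algorithms reaching $u_t$ and $u_{t'}$ in equal superposition, under a control qubit, identifying their copies of $K$. This takes $\max(t,t')$ queries. Measure the control qubit in the Hadamard basis to get a sign $\chi$. If the state is in $K_a$, output $\chi a$. If it is outside $K$, output a random sign. The score of this algorithm is $\mathrm{Re}\,\ip{u_t}{\widehat Wu_{t'}}$, so that number is at most $1-2\eps$. It follows that
\[ V_z(G)\ \leq\ 1-2\eps+2\eps\cdot2\Pr[\bt\geq T]\ \leq\ 1-2\eps+8\beta\eps . \]

Let $\Gamma$ be an optimal fortune, so that $\Gamma\succeq\pm Z$. If also $\Gamma'\succeq\pm Z'$, then
\[ \Gamma\otimes\Gamma'\pm Z\otimes Z'\ =\ \tfrac12(\Gamma+Z)\otimes(\Gamma'\pm Z')+\tfrac12(\Gamma-Z)\otimes(\Gamma'\mp Z')\ \succeq\ 0 . \]
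By induction, $\Gamma^{\otimes k}\succeq\pm Z^{\otimes k}$. By parts 1 and 2 of Lemma~\ref{progress}, the bias for $f^{\oplus k}$ is at most $(z^{-2\alpha\eps T}V_z(G))^k$. As in the proof of Theorem~\ref{main}, the base is at most $V_z(G)+3\beta\eps\leq1-2\eps+11\beta\eps$.
\end{proof}

\section{A direct product theorem against preprocessing}\label{saltsec}

We may assume that each $O_x$ is an involution. This holds for the standard oracle. In general, access to $O_x$ and $O_x^{-1}$ is the same as access to $\bigl(\begin{smallmatrix}0&O_x\\O_x^{-1}&0\end{smallmatrix}\bigr)$. With this assumption $U=U^*=U^{-1}$, and \emph{the inverse of an invertible fortune is a fortune}. Indeed, inverting $z^2U\Gamma U\preceq\Gamma$ gives $z^2\Gamma^{-1}\preceq U\Gamma^{-1}U$, and conjugating by $U$ gives $z^2U\Gamma^{-1}U\preceq\Gamma^{-1}$.

Fix an attacker for the salted game, and let $H_0$ be its $2^S$-dimensional advice space. Given oracles $x=(x^1,\dots,x^K)$, a salt $j$ and a challenge $c$, the online phase is an isometry $A_{x,j,c}:H_0\to H$, followed by a measurement $(\Pi_a)$. The isometry is a product of $T$ queries and $T+1$ isometries that depend only on $j$ and $c$. Define
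\[ M_{x,j}\ :=\ \sum_c\nu_{x^j}(c)\,A_{x,j,c}^*\Bigl(\sum_aw(x^j,c,a)\Pi_a\Bigr)A_{x,j,c},\qquad M_x\ :=\ \frac1K\sum_jM_{x,j} . \]
These are positive semidefinite operators on $H_0$. Whatever the advice, the attacker wins with probability at most $\bE_x\|M_x\|$.

\begin{lemma}\label{moment}
Let $0<z<1$ and $V:=\bE\,\omega(\bt)$. Suppose that the sequence $j_1,\dots,j_m\in[K]$ takes $d$ distinct values. Then for every unit vector $\phi\in H_0$,
\[ \bigl|\bE_x\ip{\phi}{M_{x,j_m}\cdots M_{x,j_1}\phi}\bigr|\ \leq\ z^{-2mT}V^d . \]
\end{lemma}

\begin{proof}
For each $i\in[m]$, draw a challenge $c_i\sim\nu_{x^{j_i}}$, independently given $x$. Let $I_j:=\{i:j_i=j\}$. Let $E_j$ be the space whose basis consists of the tuples $(x^j,(c_i)_{i\in I_j})$, and let $\delta_j\in E_j$ be the vector of square roots of their probabilities. Tuples for different $j$ are independent. With $\delta:=\bigotimes_j\delta_j$, the expectation in the lemma equals
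\begin{equation}\label{amp}
\bigl\langle\delta\otimes\phi,\ (A_m^*Y_mA_m)\cdots(A_1^*Y_1A_1)\,\delta\otimes\phi\bigr\rangle .
\end{equation}
Here $A_i$ applies $A_{x,j_i,c_i}$, controlled on the basis of $\bigotimes_jE_j$. Also $Y_i:=\sum_aW_{i,a}\otimes\Pi_a$, where $W_{i,a}$ is the diagonal operator on $E_{j_i}$ with entries $w(x^{j_i},c_i,a)$.

\smallskip
\emph{Choice of fortunes.} Fix $i$, and let $j:=j_i$. For each possible value $c$ of $c_i$, consider the positive game on the subspace of $E_j$ in which $c_i=c$. Its initial vector is given by the conditional distribution, its queries go to $x^j$, and its payoffs are the $W_{i,a}$. In this game the other challenges are hidden from the algorithm and do not affect the payoff. So the average over $c$ of its $t$-query success probability is $\omega(t)$.

Apply Lemma~\ref{value} for each $c$, and take the direct sum of the resulting optimal fortunes. We obtain a fortune $\Gamma_i$ on $E_j$ that is block diagonal in $c_i$ and satisfies
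\[ Y_i\preceq\Gamma_i\otimes I,\qquad\ip{\delta_j}{\Gamma_i\delta_j}\leq V . \]
By adding an arbitrarily small multiple of $I$, we may assume that $\Gamma_i$ is invertible.

\smallskip
\emph{Tracking a weighted norm.} Write each $Y_i$ in~\eqref{amp} as $Y_i^{1/2}Y_i^{1/2}$, and apply the operators one at a time to $\delta\otimes\phi$. We measure the current vector $\psi$ by $\|\psi\|_\Lambda:=\ip{\psi}{\Lambda\psi}^{1/2}$, where $\Lambda=\bigotimes_j\Lambda_j$ changes with time as follows. If $I_j$ is empty, then $\Lambda_j=I$ throughout. Otherwise, let $f:=\min I_j$ and $l:=\max I_j$. We start with $\Lambda_j=\Gamma_f$. We switch to $\Lambda_j=I$ upon applying the first factor $Y_f^{1/2}$, and to $\Lambda_j=\Gamma_l^{-1}$ upon applying the second factor $Y_l^{1/2}$.

Initially the norm is at most $V^{d/2}$. There are three kinds of steps.

\begin{itemize}
\item \emph{Queries.} Every $\Lambda_j$ is a fortune. By Lemma~\ref{progress}, each of the $2mT$ queries multiplies the norm by at most $1/z$.

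\item \emph{Other factors of $A_i$ and $A_i^*$.} These are contractions on the attacker's space, controlled by $c_i$. While they are applied, $\Lambda_{j_i}$ is one of $\Gamma_i$, $I$ and $\Gamma_i^{-1}$, all of which are block diagonal in $c_i$. So these factors commute with $\Lambda$ and do not increase the norm.

\item \emph{Factors $Y_i^{1/2}$.} These act trivially on $E_j$ for $j\neq j_i$. A switch from $\Gamma_i$ to $I$ does not increase the norm, because $Y_i\preceq\Gamma_i$. A switch from $I$ to $\Gamma_i^{-1}$ does not either, because the same inequality gives $\|\Gamma_i^{-1/2}Y_i^{1/2}\|\leq1$. In the remaining cases $\Lambda_{j_i}=I$ before and after the step, and we use $Y_i\preceq I$.
\end{itemize}

So the final vector satisfies $\|\psi\|_\Lambda\leq z^{-2mT}V^{d/2}$. At the end, $\Lambda^{-1}$ is a tensor product of identities and of $d$ fortunes $\Gamma_l$, so $\|\delta\otimes\phi\|_{\Lambda^{-1}}\leq V^{d/2}$. By the Cauchy--Schwarz inequality,
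\[ |\ip{\delta\otimes\phi}{\psi}|\ \leq\ \|\delta\otimes\phi\|_{\Lambda^{-1}}\|\psi\|_\Lambda\ \leq\ z^{-2mT}V^d . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{salt}]
Draw $j_1,\dots,j_m$ uniformly and independently. Given the earlier indices, each index repeats one of them with probability at most $m/K$. Hence $\bE\,V^d\leq(V+m/K)^m$. Summing Lemma~\ref{moment} over an orthonormal basis of $H_0$ gives
\[ \bE_x\tr M_x^m\ \leq\ 2^Sz^{-2mT}(V+m/K)^m . \]
Since $\bE_x\|M_x\|\leq(\bE_x\tr M_x^m)^{1/m}$, the attacker wins with probability at most
\[ 2^{S/m}\,z^{-2T}\bigl(\bE\,\omega(\bt)+m/K\bigr). \]
Choose $m:=\lceil S/\eta\rceil$ and $z:=e^{-\eta/T}$, so that $2^{S/m}z^{-2T}\leq e^{3\eta}$. Put $N:=\lceil2T\ln(2K)/\eta\rceil$. By~\eqref{tail}, $\Pr[\bt\geq N]\leq1/K$. Thus $\bE\,\omega(\bt)\leq\omega(N-1)+1/K$. The theorem follows, since $N-1<2T\ln(2K)/\eta$ and $m\leq S/\eta+1$.
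\end{proof}

\section{DPTs for dynamic interaction}\label{dynsec}

Section~\ref{mainsec} and the proof of Theorem~\ref{exact} place no restriction on the unitary $U$. In particular, $U$ need not be controlled on a fixed input. The space $E$ can be the private memory of an arbitrary finite quantum system, and a query can change that memory. The system may toss coins, issue challenges, release a quantum state only once, or store a quantum message to be tested at the end. So we have already proved the following.

\begin{theorem}
Theorem~\ref{main} holds for every positive game, with the score in place of the success probability. Theorem~\ref{exact} holds for every positive game $G$ with $\Suc_0(G)>0$.
\end{theorem}

Product theorems for quantum interaction were previously known when the number of rounds with each system is fixed in advance~\cite{GW}. Here the algorithm may divide its queries among the systems adaptively and in superposition, which is the quantum counterpart of the setting of~\cite[Section~10]{Dru}. Accordingly, the single-instance hypothesis must hold against algorithms that decide in superposition whether to make a query.

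Our proof of Theorem~\ref{threshold} does not extend to this setting. It reruns an algorithm on the same input, and it uses the fact that $\Theta$ commutes with $U$.

\section{Questions for future work}\label{opensec}

\begin{enumerate}
\item Theorem~\ref{threshold} allows about $\gamma^2Tk$ queries, up to logarithmic factors. The corresponding classical bound is linear in the slack. Can the quantum bound be made linear as well?

\item Theorem~\ref{salt} compares the attacker with algorithms that make $O(T\log K)$ queries. The proof gives a comparison with a random budget of mean $O(T)$. Does the theorem hold with a fixed budget of $O(T)$ queries?

\item Theorem~\ref{exact} reduces the direct product problem for a relation to the evaluation of $V_z$. Can $V_z$ be determined for natural search problems, such as finding $k$-wise collisions, and does this lead to new time--space tradeoffs?
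\end{enumerate}

\end{document}
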